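\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cX{{\mathcal X}}
\def\fY{{\mathfrak Y}}
\def\bV{{\mathbf V}}
\def\zmax{{\Z_{\rm max}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\ie}{{\it i.e.\/}\ }
\newcommand{\cf}{{\it cf.\/}\ }

\begin{document}

\title[Uniformization and characteristic one]{Non-archimedean uniformization and projective spaces in characteristic one}
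\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Characteristic one, Drinfeld space, Semistable reduction, Hyperplane arrangements, Buildings.}

\begin{abstract}
We prove the converse of the uniformization theorem of Mustafin and Kurihara, and thereby extend to all dimensions Mumford's theorem on totally degenerate curves. Assume that a variety of dimension at least two over a complete discretely valued field has a proper strictly semistable model with ample dualizing sheaf, whose components are compactified complements of hyperplanes. Then it is a quotient of the Drinfeld space of a {\em locally compact subfield} by an arithmetic group. Neither this subfield, nor its finite residue field, nor a building occurs in the hypotheses. They are extracted from the dual complex, which turns out to be covered by a projective space over the semifield $\zmax$.
\end{abstract}

\maketitle
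\tableofcontents

\section{Introduction}

The purpose of this paper is to characterize the varieties uniformized by the Drinfeld space in terms of their reduction. The link between the two sides is a projective geometry in characteristic one.

Connes and Consani showed in \cite{CC} that the cyclic and epicyclic categories are categories of projective spaces over the semifield $\F=\zmax=(\Z\cup\{-\infty\},\max,+)$. Their spaces $\P(\F^{(j)})$ have $j$ points and give a meaning to the geometry over the absolute point imagined by Tits \cite{Tits1}. The motivation of that work is arithmetic, and one would like to know whether a geometry of this kind is rigid enough to produce an arithmetic object which was not put in at the start. We show that this happens at a finite place, in the setting of non-archimedean uniformization.

Let $K$ be a complete discretely valued field, with ring of integers $R$ and residue field $k$. Mumford's theorem \cite{Mum} has two halves. The quotient by a Schottky group is a curve whose stable reduction is a union of projective lines, and conversely every curve with such a split reduction is a Schottky quotient. Mustafin \cite{Mus} and Kurihara \cite{Kur} extended the first half to dimension $n$. They attach a projective scheme $\cX_\Gamma$ to a local field $K_0$ and a torsion free discrete cocompact subgroup $\Gamma\subset\PGL_{n+1}(K_0)$, as the quotient by $\Gamma$ of the formal model of the Drinfeld space \cite{Dr}. This scheme is semistable, its dualizing sheaf is ample, and the open components of its special fibre are complements of hyperplanes in $\P^n$. Much is known about these quotients: they determine $\Gamma$ \cite{Ber,IK}, they include certain Shimura varieties \cite{RZ,Var}, and they satisfy the weight-monodromy conjecture \cite{Ito}. Products of Drinfeld half planes were recently used to construct fake quadrics \cite{MV}. All these results start from a group or from a moduli problem. To our knowledge the second half of Mumford's theorem, which starts from the reduction alone, has had no counterpart in higher dimension. Our main result (Theorem~\ref{main}) provides it.

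\smallskip
{\em Let $\cX$ be a proper strictly semistable $R$-scheme of relative dimension $n\geq 2$, with connected special fibre and ample dualizing sheaf. Assume that each component of the special fibre, deprived of its intersections with the other ones, is the complement of finitely many hyperplanes in $\P^n_k$. Then $K$ contains a local field $K_0$, and $\cX$ is the base change to $R$ of a scheme $\cX_\Gamma$ with $\Gamma\subset\PGL_{n+1}(K_0)$.}
\smallskip

The hypotheses are the literal transcription of those of Mumford, but the conclusion is much stronger than for curves. The arrangements of hyperplanes are arbitrary, they may vary with the component, and $k$ is any field. Nevertheless $k$ is forced to have positive characteristic, every arrangement consists of all the hyperplanes over a finite field, and the fundamental group of the dual complex is arithmetic. When $K$ has characteristic zero the variety is moreover a quotient of the complex ball (Corollary~\ref{cor}).

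In \S\ref{sectlin} we prove that all the arrangements are finite projective geometries. The conormal bundle of a double divisor is estimated from above on one side of the divisor and from below on the other. The comparison yields a global count which runs opposite to the inequality between points and hyperplanes of a matroid, so that equality holds on every component. The local ingredients are the wonderful models of \cite{DP}, the log canonical models of arrangements (\cf\cite{HKT}) and the incidence method of \cite{Greene,DW}.

In \S\ref{sectchar1} we show that the gluing of two components rotates their flags cyclically. It follows that the universal cover of the dual complex is the projective space $\P(\cE)$ of a semimodule $\cE$ over $\zmax$, and that its simplices are the spaces $\P(\F^{(j)})$ of \cite{CC}. Here we rely on the local characterization of buildings \cite{Tits2} and on their description as lattices \cite{Abels,Hirai}.

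In \S\ref{sectlift} we lift this geometry to $K$. The $\zmax$-valued pairing which gives the self-duality of the cyclic category in \cite{CC} attaches a line bundle to each element of $\cE$. We prove that the sections of these bundles form lattices in a single vector space of dimension $n+1$. This reverses the passage from lattices to degenerations of \cite{Mus,CHSW}, and it produces both the field $K_0$ and the uniformization.

The result concerns one place at a time, and we make no claim on the global questions which motivate \cite{CC}. The role of each hypothesis is discussed in Remark~\ref{sharp}.

\section{Linear varieties with normal crossings}\label{sectlin}

In this section $k$ is an arbitrary field and only the special fibre is involved. We write line bundles additively.

\subsection{Wonderful models}

An {\em arrangement} $M=(V,E)$ is a $k$-vector space $V$ together with a finite spanning set $E$ of pairwise non-proportional non-zero vectors. These are linear forms on $\P(V):={\rm Proj}\,{\rm Sym}\,V$, and $U\subset\P(V)$ denotes the complement of their zeros. For $F\subset E$ we let $V_F$ be the span of $F$ and $\rk F=\dim V_F$. The set $F$ is a {\em flat} if $F=E\cap V_F$. One then has the arrangement $M|F=(V_F,F)$, and the arrangement $M/F$ formed in $V/V_F$ by the classes $\bar g$ of the $g\notin F$, taken up to proportionality. The elements of $M/F$ correspond to the flats which cover $F$.

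One says that $M$ is {\em connected} if there is no non-trivial partition $E=E_1\sqcup E_2$ with $V=V_{E_1}\oplus V_{E_2}$. A flat $F$ is connected if $M|F$ is so. The join of connected flats with a common element is connected. A {\em projective geometry} is an arrangement whose lattice of flats is modular and whose flats of rank two have at least three elements.

We recall from \cite{DP} the {\em wonderful model} $W=W(M)$. It is obtained from $\P(V)$ by blowing up the subspaces defined by the flats, in order of increasing dimension. The boundary $\partial=W\setminus U$ has simple normal crossings. Its components $D_F$ are indexed by the flats $F\neq\emptyset,E$, and its strata by the chains of such flats. One has
\begin{equation}\label{AB}
D_F=A\times B,\qquad A=W(M|F),\quad B=W(M/F),
\end{equation}
and $D_G$ cuts on $D_F$ a boundary divisor of $A$ if $G\subsetneq F$, and one of $B$ if $G\supsetneq F$. Let $\alpha$ be the pull-back of $\cO(1)$. The section $e\in E$ of $\alpha$ has divisor $\sum_{F\ni e}D_F$. For a non-empty flat $G$ we set
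\[
\alpha_G:=\alpha-\sum_{F\supset G}D_F,\qquad \beta:=\partial-\alpha .
\]
In particular $\alpha_E=\alpha$. We denote by $\alpha_A,\beta_A,\alpha_B,\beta_B$ the classes $\alpha,\beta$ of the two factors in \eqref{AB}.

\begin{lem}\label{wond}
$(i)$~The bundle $\alpha_G$ is generated by its sections and $H^0(W,\alpha_G)=V_G$. The divisor of its section $e\in G$ is the sum of the $D_F$ with $e\in F$ and $F\not\supset G$.

$(ii)$~The $1/e$, $e\in E$, form a basis of $H^0(W,\beta)$.

$(iii)$~On $D_F$ one has $\alpha=\alpha_B$, $\alpha_F=\alpha_A$ and $-D_F=\alpha_A+\beta_B$.

$(iv)$~For each basis $I\subset E$ the bundle $K_W+\partial$ has a section with divisor $\sum_F(\rk F-|I\cap F|)D_F$. These sections generate it, and it is big if and only if $M$ is connected.
\end{lem}

\proof We may assume $\dim V\geq2$.

$(i)$~The sections of $\alpha_G$ are the linear forms vanishing on the subspace defined by $G$, and the formula for the divisor is clear. The flats $F$ such that $D_F$ contains a given point form a chain. An element of $G$ outside the largest member of this chain which does not contain $G$ gives a section not vanishing at that point.

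$(ii)$~A section $s$ of $\beta$ is a rational section of $-\alpha$ with at most simple poles along $\partial$. The rational function $es$ is regular near $D_{\{e\}}$, so it restricts to a constant $c_e$ on this divisor. Then $s-\sum c_e/e$ is a regular section of $\cO(-1)$ on $\P(V)$, hence it is zero. The $1/e$ are independent since their poles on $\P(V)$ are distinct.

$(iii)$~The first two equalities describe the projections in \eqref{AB}. They give $-D_F=\alpha_A-\alpha_B+\partial_B$.

$(iv)$~The section is the form $\omega_I=\Omega/\prod_{e\in I}e$, where $\Omega$ trivializes $K_{\P(V)}(\dim V)$ and vanishes to order $\rk F-1$ along $D_F$. Every chain of flats admits an adapted basis, so the $\omega_I$ have no common zero. If $M$ is connected, any two elements $e,e'$ lie in a common circuit, hence $e/e'$ is a ratio $\omega_I/\omega_{I'}$. These ratios generate the function field. If $M$ is not connected, $U$ has a factor ${\mathbb G}_m$ and is not of log general type.\endproof

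\subsection{The two sides of a double divisor}

From now on $n\geq2$ and $N:=n+1$. Let $X$ be a proper connected $k$-scheme of dimension $n$ with simple normal crossings. We denote by $X_v$ its components, by $\partial_v\subset X_v$ the intersection with the other components, and we set $U_v=X_v\setminus\partial_v$. A {\em double divisor} is a connected component $D$ of an intersection $X_v\cap X_w$, $v\neq w$. It has two conormal bundles, $\nu$ in $X_v$ and $\nu'$ in $X_w$. The remaining components of $X$ cut on $D$ a divisor $\partial_D$.

\begin{defn}\label{stablin}
We say that $X$ is a {\em stable linear variety} if

$a)$~each $U_v$ is isomorphic to the complement of finitely many $k$-rational hyperplanes in $\P^n_k$;

$b)$~each $K_{X_v}+\partial_v$ is ample;

$c)$~on each double divisor one has the triple point formula
\begin{equation}\label{triple}
\nu+\nu'=\partial_D\quad\text{in }\Pic(D).
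\end{equation}
\end{defn}

We fix such an $X$ and an isomorphism as in $a)$ for each $v$. By $b)$ the variety $U_v$ is of log general type. Thus the equations of the hyperplanes span the space of linear forms, and they form a connected arrangement $M_v=(V_v,E_v)$ of rank $N$.

The log canonical ring of $U_v$ does not depend on the normal crossing compactification. Hence Lemma~\ref{wond}~$(iv)$ and $b)$ give a birational morphism
\[
p:W(M_v)\to X_v,\qquad K_W+\partial=p^*(K_{X_v}+\partial_v),
\]
which is the identity on $U_v=p^{-1}(U_v)$. Each component of $\partial_v$ is the birational image of a unique $D_F$, and we call these flats $F$ {\em visible}. A flat is visible exactly when $K_W+\partial$ is big on $D_F$. By adjunction and Lemma~\ref{wond}~$(iv)$, this means that both $M_v|F$ and $M_v/F$ are connected.

In what follows $D\subset X_v\cap X_w$ is a double divisor. It corresponds to a flat $F$ of $M_v$, of rank $r$, and to a flat $F'$ of $M_w$, of rank $r'$. We let $T_F$ be the set of elements of $M_v/F$ for which the corresponding cover of $F$ is connected.

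\begin{lem}\label{bounds}
$(i)$~The pull-back to $D_F$ gives an inclusion
\[
H^0(D,\nu)\subset V_F\otimes{\rm span}\{1/\bar g\mid \bar g\in T_F\}\subset H^0(D_F,\alpha_A+\beta_B).
\]

$(ii)$~The functions $g'/e'$ on $X_w$, with $e'\in F'$ and $g'\in E_w\setminus F'$, define sections of $\nu$ without zeros outside $\partial_D$. They span a space of dimension $(N-r')|F'|$, and their ratios generate the function field of $D$.
\end{lem}

\proof $(i)$~One has $p^*D=D_F+\sum_{G\neq F} m_GD_G$ with $m_G\geq0$. By Lemma~\ref{wond}, a section of $\nu$ thus gives a section $\sum a_{\bar g}\otimes 1/\bar g$ of $\alpha_A+\beta_B$, with $a_{\bar g}\in V_F$, which vanishes on $D_F\cap D_G$ whenever $m_G>0$. If $r=n$ there is nothing more to prove, since $E_v$ is connected.

Assume $r<n$ and let $G$ be the cover of $F$ associated to some $\bar g\notin T_F$. Among the sections $1/\bar h$ of $\beta_B$, only $1/\bar g$ is non-zero on $D_F\cap D_G$. So it is enough to show that $m_G>0$, \ie that $p(D_G)\subset D$. Since $F$ is connected and $G$ is not, one has $G=F\cup\{g\}$. The flat $F$ defines a point of $\P(V_G)$. Let $C\subset D_G=W(M_v|G)\times W(M_v/G)$ be the product of the strict transform of a general line through this point by a general point. The curve $C$ meets $D_F$ and $D_{\{g\}}$, and no other boundary divisor except $D_G$. If the basis $I$ contains a basis of $G$, then $\omega_I$ vanishes on none of these three divisors. Hence $(K_W+\partial)\cdot C=0$ and $p$ contracts $C$ to a point of $D$. The curves $C$ cover a dense subset of $D_G$.

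$(ii)$~The order of $g'/e'$ along a boundary divisor is $1$, $0$ or $-1$, and it is $-1$ along $D$. Thus $g'/e'$ is a section of $\cO(\partial_w)$ whose zeros lie in the components of $\partial_w$ other than $D$. By \eqref{triple} the restriction of $\cO(\partial_w)$ to $D$ is $\partial_D-\nu'=\nu$. On $D_{F'}$ these sections are, up to a common factor, the products $1/e'\otimes\bar g'$. The last two statements follow, using Lemma~\ref{wond}~$(ii)$.\endproof

We say that an element of an arrangement is {\em full} if every flat of rank two containing it has at least three elements. All the flats containing a full element are connected.

\begin{prop}\label{full}
$(i)$~Each $M_v$ has a connected flat of rank $n$. Every such flat is visible.

$(ii)$~If $r=n$, then $F'$ consists of a single element, and this element is full.
\end{prop}

\proof $(i)$~The second statement is clear. For the first one, let $F$ be any visible flat, and assume $r<n$. By Lemma~\ref{bounds}~$(ii)$ the ratios of sections of $\nu$ generate a field of transcendence degree $N-2$. By Lemma~\ref{bounds}~$(i)$ this degree is at most $(r-1)+(\rk T_F-1)$. Hence $T_F$ spans $V_v/V_F$. The join of the covers of $F$ associated to $n-r$ independent elements of $T_F$ is a connected flat of rank $n$.

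$(ii)$~Lemma~\ref{bounds} gives $(N-r')|F'|\leq h^0(\nu)\leq n$. If $r'\geq 2$, the connected flat $F'$ has at least $r'+1$ elements, and $(N-r')(r'+1)=N+r'(n-r')>n$. Thus $F'=\{e'\}$.

The open stratum of $D_F=W(M_v|F)$ is mapped to $D\setminus\partial_D$, because the inverse image of another component of $\partial_v$ is a union of divisors $D_G$ with $G\neq F$. So each section $g'/e'$ of $\nu$ pulls back to a linear form in $V_F$ without zeros on this stratum, \ie to a multiple of an element of $F$. This shows that $M_w/F'$ has at most $|F|$ elements. On the other hand, Lemma~\ref{bounds} with the two sides exchanged gives
\[
|F|\leq h^0(\nu')\leq |T_{F'}|.
\]
Therefore $T_{F'}$ contains all the elements of $M_w/F'$, which means that $e'$ is full.\endproof

\subsection{The appearance of finite projective geometries}

We use the theorem of Greene \cite{Greene}: a finite geometric lattice with as many coatoms as atoms is modular. The next lemma refines the incidence argument of \cite{DW}.

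\begin{lem}\label{radon}
Let $M$ be an arrangement of rank $n+1\geq3$. Let $P$ be the number of its connected flats of rank $n$, and $Q$ the number of its full elements. Then $Q\leq P$. If $Q=P>0$, then $M$ is a projective geometry.
\end{lem}

\proof For $c:E\to\Q$ we set $c(G)=\sum_{e\in G}c(e)$ and $t=c(E)$. The letter $H$ denotes flats of rank $n$. A flat $G$ of rank $<n$ has $d_G\geq2$ covers $G'$, and the sets $G'\setminus G$ form a partition of $E\setminus G$. Thus
\begin{equation}\label{rec}
(d_G-1)\,c(G)=\sum_{G'}c(G')-t.
\end{equation}
If all the $c(H)$ are $\geq0$ then $t\geq0$, since otherwise \eqref{rec} would give $c(\emptyset)>0$ by descending induction. If all the $c(H)$ vanish, we apply this to $\pm c$ and get $t=0$, hence $c=0$ by \eqref{rec}. So the map $c\mapsto(c(H))_H$ is injective. It sends functions supported on full elements to functions supported on connected flats, whence $Q\leq P$.

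Assume $Q=P>0$ and let $H_0$ be connected. There is then a function $c$, supported on full elements, with $c(H_0)=1$ and $c(H)=0$ for $H\neq H_0$. If $t$ were zero, \eqref{rec} would give $c(G)\geq0$ for all $G$ and $c(G)>0$ for all $G\subset H_0$, which is absurd for $G=\emptyset$. Thus $t>0$, and \eqref{rec} gives $c(G)<0$ for all flats $G\not\subset H_0$ of rank $<n$. Since $n\geq 2$, every element outside $H_0$ lies in the support of $c$, and is therefore full. It follows that all the flats $H$ are connected. The injectivity now gives $P\geq|E|\geq Q$. Hence all elements are full and there are exactly $|E|$ flats $H$. One concludes by Greene's theorem.\endproof

\begin{thm}\label{rigid}
Let $X$ be a stable linear variety of dimension $n\geq2$.

$(i)$~Each $M_v$ is a projective geometry and $X_v=W(M_v)$.

$(ii)$~For every double divisor one has $r=n$ if and only if $r'=1$.
\end{thm}

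\proof Let $P_v,Q_v$ be the numbers of Lemma~\ref{radon} for $M_v$. By Proposition~\ref{full}, passing to the other side of a double divisor defines an injection from the pairs formed by a component and a connected flat of rank $n$ to the pairs formed by a component and a full element. Thus $\sum P_v\leq\sum Q_v$. Since $Q_v\leq P_v$ and $P_v>0$, one gets $Q_v=P_v>0$ for all $v$, and each $M_v$ is a projective geometry. The injection is then a bijection and all elements are full, which proves $(ii)$. In a projective geometry all the flats $F\neq\emptyset,E$ are visible. So $p$ is a birational morphism of smooth proper varieties which contracts no divisor, and it is an isomorphism.\endproof

\section{The dual complex as a projective space over $\zmax$}\label{sectchar1}

In this section we determine how the components of a stable linear variety $X$ are glued, and we encode the answer by a semimodule over $\zmax$. We denote by $\Delta$ the dual complex of $X$.

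\subsection{The cyclic structure}

By Theorem~\ref{rigid} a double divisor has two decompositions $D=A\times B=A'\times B'$, given by \eqref{AB} on its two sides. We label by $r(v,w):=r$ the corresponding edge of $\Delta$, oriented from $v$ to $w$.

\begin{prop}\label{swap}
$(i)$~One has $r+r'=N$, $\alpha_{A'}=\alpha_B$ and $\alpha_{B'}=\alpha_A$.

$(ii)$~The labels $r(v,w)$ form a $1$-cocycle on $\Delta$ with values in $\Z/N\Z$.
\end{prop}

\proof $(i)$~We may extend the field $k$. Since $\partial_D=\alpha_A+\beta_A+\alpha_B+\beta_B$, formula \eqref{triple} reads
\begin{equation}\label{triple2}
\alpha_{A'}+\beta_{B'}=\beta_A+\alpha_B.
\end{equation}
If $(r,r')=(n,1)$, then $B$ and $A'$ are points. Thus $\beta_{B'}=\beta_A$, which gives $\alpha_{B'}=\alpha_A$. The case $(1,n)$ is symmetric. By Theorem~\ref{rigid}~$(ii)$ we may now assume that the four factors have positive dimension.

One has $\Pic(D)=\Pic(A)\oplus\Pic(B)$, so $\alpha_{A'}$ is the external product of two globally generated bundles. The morphism defined by its sections factors through a Segre embedding, and it is onto a projective space. Hence one of the two bundles has a one-dimensional space of sections, and it is trivial. Thus $\alpha_{A'}$ comes from $A$ or from $B$. The same holds for $\alpha_{B'}$, and since $\alpha_{A'}+\alpha_{B'}$ is big, the two classes come from different factors. The birational morphism from $D$ to a product of two projective spaces defined by $\alpha_{A'}$ and $\alpha_{B'}$ is therefore a product of two birational morphisms defined on $A$ and on $B$. So the general fibres of the projections to $A'$ and $B'$ are those of the projections to $A$ and $B$, in some order.

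If $\alpha_{A'}$ came from $A$, one would have $r'=r$, and the restriction of \eqref{triple2} to a general fibre $A\times\{b\}=A'\times\{b'\}$ would give $\alpha_{A'}=\beta_A$. This is impossible, since $h^0(\alpha_{A'})=r<|F|=h^0(\beta_A)$. Thus $\alpha_{A'}$ comes from $B$ and $r'=N-r$. Restricting \eqref{triple2} to a general fibre $\{a\}\times B$ gives $\alpha_{A'}=\alpha_B$. The last equality follows by symmetry.

$(ii)$~A triangle $(v,w,u)$ containing our edge is a component $S$ of $\partial_D$. It corresponds to a flat $G$ of $M_v$ and to a flat $G'$ of $M_w$. The morphism defined by $\alpha_A$ maps $S$ onto a linear subspace of codimension $\rk G$ if $G\subset F$, and onto the whole space otherwise. The morphism defined by $\alpha_{B'}$ maps $S$ onto a subspace of codimension $\rk G'-r'$ if $G'\supset F'$, and onto the whole space otherwise. By $(i)$, either $G\subset F$, $G'\supset F'$ and $\rk G'=\rk G+r'$, or $G\supset F$ and $G'\subset F'$. In the second case $\rk G=\rk G'+r$ by symmetry. In both cases $r(v,u)\equiv r(v,w)+r(w,u)$ modulo $N$.\endproof

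\subsection{The semimodule $\cE$}\label{sectE}

Let $\cB$ be the universal cover of $\Delta$ and $\Gamma$ its group of deck transformations. We keep the notations $X_v$, $M_v$, $V_v$ for the vertices $v$ of $\cB$. By Proposition~\ref{swap} these vertices have a type $\tau(v)\in\Z/N\Z$ such that $\tau(w)-\tau(v)\equiv r(v,w)$.

\begin{prop}\label{build}
The complex $\cB$ is a thick, locally finite building of type $\tilde A_n$.
\end{prop}

\proof The link of a vertex $v$ is the flag complex of the finite projective geometry $M_v$, and its flats of rank $j$ have type $\tau(v)+j$. Thus the $n$-simplices of $\cB$ form a chamber system of type $\tilde A_n$ whose proper residues are thick finite buildings. By the theorem of Tits (\cite{Tits2}, \cf\cite{Ronan}, Chapter~4), the universal $2$-cover of a chamber system whose spherical residues of rank three are buildings is a building. Since buildings are simply $2$-connected, this cover is an isomorphism on the residue of each vertex. It is therefore a topological covering of $\cB$, hence an isomorphism.\endproof

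We endow $\cB$ with its complete system of apartments. Let $\cE$ be the set of pairs $x=(v,m)$, where $v$ is a vertex and $m\in\Z$ is congruent to $\tau(v)$. We set $h(x)=m$ and $x+1=(v,m+N)$. For $z\in\cE$ above $v$ and a neighbour $w$ of $v$, let $z'$ be the element above $w$ with $h(z')=h(z-1)+r(v,w)$. The relations $z-1<z'<z$ generate an order on $\cE$. This is the construction of \cite{Hirai}, \S3 (\cf also \cite{Abels}), where the following facts are proved for any building of type $\tilde A_n$.

\smallskip
$-$~The ordered set $\cE$ is a modular lattice graded by $h$, and $x\mapsto x+1$ is an automorphism.

$-$~The interval $[z-1,z]$ is the lattice associated to the link of $v$, here the lattice of flats of $M_v$.

$-$~The inverse image of an apartment is a sublattice isomorphic to $\Z^N$. On it $h$ is the sum of the coordinates up to a constant, and $x+1=x+(1,\ldots,1)$.
\smallskip

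After adjoining a smallest element, $\cE$ is thus a semimodule over $\zmax$, with addition $\vee$. Its projective space $\P(\cE)$ in the sense of \cite{CC} is the set of vertices of $\cB$. The simplices with $j$ vertices are the totally ordered subsemimodules of rank $j$, which are the copies of $\F^{(j)}$. The formula which defines the duality in \cite{CC} makes sense on $\cE$:
\begin{equation}\label{pairing}
\langle x,z\rangle:=\min\{m\in\Z\mid x\leq z+m\}.
\end{equation}
In an apartment it is given by $\max_i(x_i-z_i)$. For $x\in\cE$ and a vertex $v$, there is a unique $z$ above $v$ with $\langle x,z\rangle=0$. We set
\[
G(x,v):=x\vee(z-1)\in[z-1,z],\qquad \ell_x(v):=h(z)-h(x)\geq0.
\]
We view $G(x,v)$ as a non-empty flat of $M_v$.

\begin{lem}\label{desc}
$(i)$~One has $G(x,v)=E_v$ only if $x$ lies above $v$.

$(ii)$~Let $w$ be the neighbour of $v$ associated to a flat $F$. Then $\ell_x(w)<\ell_x(v)$ if $F\supset G(x,v)$, and $\ell_x(w)>\ell_x(v)$ otherwise.
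\end{lem}

\proof $(i)$~In an apartment containing $x$ and $z$, the equalities $\max(x_i,z_i-1)=z_i$ imply $x=z$.

$(ii)$~Let $z-1<z'<z$ represent $F$. If $F\supset G(x,v)$, \ie if $x\leq z'$, then $\langle x,z'\rangle=0$. Otherwise $\langle x,z'\rangle=1$, so that $\langle x,z'+1\rangle=0$, and $z'+1>z$.\endproof

\section{From $\zmax$ to a local field}\label{sectlift}

In this section $K$ is a complete discretely valued field, with ring of integers $R$, uniformizer $\pi$, normalized valuation $\val$ and residue field $k$. We say that an $R$-scheme $\cX$ is {\em strictly semistable} if there is a non-zero $\varpi\in\pi R$ such that every point of the special fibre has a Zariski neighbourhood which is \'etale over
\[
{\rm Spec}\,R[t_0,\ldots,t_n]/(t_0\cdots t_s-\varpi)
\]
for some $s$. We do not require $\varpi$ to be a uniformizer, so that the notion is stable under extension of $K$. We set $d=\val(\varpi)$.

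The local equations $t_i$ define Cartier divisors $Z_v=d\,X_v$ whose sum is the divisor of $\varpi$. For $w\neq v$ the divisor $Z_w$ cuts on $X_v$ the reduced divisor $X_v\cap X_w$. Restricting the sum of the $Z_v$ to a double divisor gives \eqref{triple}. We assume from now on that $\cX$ is proper and that its special fibre $X$ is a stable linear variety of dimension $n\geq2$.

\subsection{Line bundles associated to the elements of $\cE$}

For a simplex $\sigma$ of $\Delta$, the union of the open strata indexed by the faces of $\sigma$ is open in $X$. We glue the corresponding open subsets of the formal completion $\hat\cX$ according to $\cB$. This gives a formal scheme $\fY$, covered by open subsets $\fY_\sigma$ indexed by the simplices of $\cB$, such that $\hat\cX=\Gamma\backslash\fY$. Its special fibre $Y$ has dual complex $\cB$ and components $X_v$. We write $\alpha_v$ for the class $\alpha$ of $X_v$.

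For $x,y\in\cE$, the difference $\langle x,z\rangle-\langle y,z\rangle$ depends only on the vertex $w$ below $z$, and it is bounded. We take it as the coefficient of $Z_w$ in a Cartier divisor $Z(x,y)$ on $\fY$. One has $Z(x,y)+Z(y,z)=Z(x,z)$, and $Z(x+1,x)$ is the divisor of $\varpi$. For any $z$ above $v$,
\begin{equation}\label{twist}
\alpha_{G(x,v)}=\alpha_v+Z(x,z)|_{X_v}.
\end{equation}
Indeed, we may assume $\langle x,z\rangle=0$. The coefficient of $Z_v$ is then $0$. The coefficient at a neighbour $z-1<z'<z$ is $\langle x,z'\rangle-1$, which is $-1$ if $z'\geq G(x,v)$ and $0$ otherwise.

\begin{lem}\label{glue}
For each $x\in\cE$ there is a line bundle $L_x$ on $Y$, unique up to isomorphism, whose restriction to every $X_v$ is $\alpha_{G(x,v)}$.
\end{lem}

\proof Let $D=X_v\cap X_w$ correspond to the flat $F$ and to $z-1<z'<z$. By \eqref{twist}, the difference of the two prescribed classes on $D$ is $\alpha_v+Z(z',z)-\alpha_w$. Since $G(z',v)=F$, this is $\alpha_F-\alpha_w=\alpha_A-\alpha_{B'}$, which vanishes by Proposition~\ref{swap}. We choose isomorphisms along the double divisors. The strata of $Y$ are proper and geometrically connected, so the defect of compatibility on triple intersections is a $2$-cocycle on $\cB$ with values in $k^\times$. Two gluings differ by a $1$-cocycle. Both assertions follow since $\cB$ is contractible.\endproof

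\begin{prop}\label{coh}
$(i)$~One has $H^i(Y,\cO)=H^i(Y,L_x)=0$ for $i>0$, and $H^0(Y,\cO)=k$.

$(ii)$~For every vertex $v$ the restriction map $H^0(Y,L_x)\to H^0(X_v,\alpha_{G(x,v)})$ is surjective. It is bijective when $x$ lies above $v$.
\end{prop}

\proof The function $\ell_x$ has finite level sets. We enumerate the vertices $v_0,v_1,\ldots$ so that $\ell_x$ is non-decreasing, and we set $Y_j=X_{v_0}\cup\cdots\cup X_{v_j}$. The vertex $v_0$ is the one below $x$. Let $j>0$, $v=v_j$ and $G=G(x,v)$. By Lemma~\ref{desc} one has $G\neq E_v$, and $Y_{j-1}$ cuts on $X_v$ the divisor $\sum_{F\supset G}D_F$, whose class is $\alpha_v-\alpha_G$. For $m=0,1$ we get exact sequences
\[
0\to\cO_{X_v}\big((m+1)\alpha_G-\alpha_v\big)\to L_x^{\otimes m}|_{Y_j}\to L_x^{\otimes m}|_{Y_{j-1}}\to0.
\]
The first term has no cohomology. Indeed, by Lemma~\ref{wond}~$(i)$ it is the pull-back of a line bundle on the blow-up of $\P(V_v)$ along the subspace defined by $G$. This blow-up is a projective bundle over $\P(V_G)$ with fibres of dimension $N-\rk G>0$, and our line bundle has degree $-1$ on the fibres. It remains to recall that a birational morphism $f$ of smooth projective varieties satisfies $Rf_*\cO=\cO$ in any characteristic \cite{CR}.

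Thus all the restriction maps $H^i(Y_j,L_x^{\otimes m})\to H^i(Y_{j-1},L_x^{\otimes m})$ are bijective. Locally on $Y$ the sequence $Y_j$ is stationary, so one may pass to the limit and obtain
\[
H^i(Y,L_x^{\otimes m})=H^i(X_{v_0},m\alpha_{v_0})=H^i(\P(V_{v_0}),\cO(m)).
\]
This proves $(i)$, and $(ii)$ for $v_0$.

We prove $(ii)$ for $v=v_j$ by induction on $j$. The neighbour $w$ associated to the flat $G$ precedes $v$. So the global sections generate $L_x$ on $X_w$, hence on $D_G=X_v\cap X_w$. The morphism defined by $\alpha_G$ maps $D_G$ onto $\P(V_G)$. A subspace of $H^0(X_v,\alpha_G)=V_G$ without common zero on $D_G$ is therefore equal to $V_G$.\endproof

\subsection{Realization of $\cE$ by lattices}

Since $H^1(Y,\cO)=H^2(Y,\cO)=0$, every line bundle on $Y$ lifts to $\fY$, uniquely up to isomorphism, and $H^0(\fY,\cO)=R$. We fix $o\in\cE$ and a lift $\cL_o$ of $L_o$, and we set
\[
\cL_x:=\cL_o(Z(x,o)),\qquad\Lambda_x:=H^0(\fY,\cL_x),\qquad\bV:=\Lambda_o\otimes_RK.
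\]
By \eqref{twist}, $\cL_x$ lifts $L_x$. By Proposition~\ref{coh}, $\Lambda_x$ is a free $R$-module of rank $N$ which generates $\cL_x$, and $\Lambda_x/\pi\Lambda_x=H^0(Y,L_x)$. For $z$ above $v$ we identify $\Lambda_z/\pi\Lambda_z$ with $V_v$, up to a scalar. The coefficients of $Z(x,o)$ are bounded, so all the $\Lambda_x$ are lattices in $\bV$.

\begin{prop}\label{latt}
$(i)$~One has $\Lambda_{x-1}=\varpi\Lambda_x$, and $\Lambda_x\subset\Lambda_y$ if and only if $x\leq y$.

$(ii)$~If $z$ lies above $v$ and $\langle x,z\rangle=0$, the image of $\Lambda_x$ in $\Lambda_z/\pi\Lambda_z=V_v$ is the span of $G(x,v)$.

$(iii)$~For $x\leq y$ the length of $\Lambda_y/\Lambda_x$ is $d\,(h(y)-h(x))$.

$(iv)$~For each apartment $\Z^N\subset\cE$ there is a basis $(b_i)$ of $\bV$ such that
\[
\Lambda_x=\bigoplus_i\varpi^{-x_i}R\,b_i,\quad\forall x\in\Z^N.
\]
\end{prop}

\proof $(i)$~The first equality is clear. If $x\leq y$, the divisor $Z(y,x)$ is effective. Conversely, $\Lambda_x\subset\Lambda_y$ implies $\cL_x\subset\cL_y$ by global generation. Hence $\langle x,y\rangle\leq\langle y,y\rangle=0$.

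$(ii)$~The inclusion $\cL_x\to\cL_z$ restricts on $X_v$ to the natural map $\alpha_{G(x,v)}\to\alpha_v$. One applies Proposition~\ref{coh}~$(ii)$.

$(iii)$~We may assume that $y$ covers $x$. By $(ii)$ the inclusion $\Lambda_x\subset\Lambda_y$ has rank $n$ modulo $\pi$, so its elementary divisors are $1,\ldots,1,c$. Those of $\Lambda_{y-1}\subset\Lambda_x$ are then $\varpi,\ldots,\varpi,\varpi/c$. By $(ii)$ this second inclusion has rank one modulo $\pi$. Hence $\val(c)=d$.

$(iv)$~We fix $i$. For $m\geq1$ let $y_m\in\Z^N$ have its $i$-th coordinate equal to $0$ and the other ones equal to $-m$. By $(ii)$ there is $\xi_m\in\Lambda_{y_m}$ whose image in $\Lambda_0/\pi\Lambda_0$ spans the line of the atom $y_1$. The lattice $\Lambda_{y_m}$ contains $R\xi_m+\varpi^m\Lambda_0$, and it is equal to it by $(iii)$. After multiplication by units one has $\xi_{m+1}\equiv\xi_m$ modulo $\varpi^m\Lambda_0$. The limit $b_i$ belongs to all the $\Lambda_{y_m}$.

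The $N$ atoms obtained for the various $i$ are independent, so $(b_i)$ is a basis of $\Lambda_0$. For $x\in\Z^N$ and $m$ large one has $y_m+x_i\leq x$, whence $\varpi^{-x_i}b_i\in\Lambda_x$. This gives one inclusion, and equality follows from $(iii)$.\endproof

\subsection{The local field}

We recall the following facts (\cf\cite{AB}, Chapter~11). The building at infinity of $\cB$ is a thick building of type $A_n$, \ie the flag complex of an irreducible projective geometry $\Pi$ of dimension $n$. Its apartments correspond bijectively to those of $\cB$. A simplex of $\cB$ and a simplex at infinity always belong to a common apartment.

\begin{prop}\label{field}
There are a local field $K_0\subset K$, whose uniformizers have valuation $d$, and a $K_0$-form $\bV_0$ of $\bV$, such that the $\Lambda_x$ are exactly the $R$-spans of the lattices of $\bV_0$. In particular $\cB$ is the Bruhat--Tits building of $\PGL_N(K_0)$.
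\end{prop}

\proof In an apartment $\Z^N$, the vertices at infinity are the end points of the rays $x-m1_{J^c}$, $m\geq0$, where $J$ is a non-empty proper subset of $\{1,\ldots,N\}$. To such a ray we associate the $K$-span of the intersection of its lattices. By Proposition~\ref{latt}~$(iv)$ this is the span of the $b_i$, $i\in J$. It depends only on the end point, because the lattices along two parallel rays agree up to bounded powers of $\varpi$. Any two elements of $\Pi$ lie in a common apartment. We thus obtain an embedding of $\Pi$ in the lattice of subspaces of $\bV$ which preserves ranks, joins and meets.

The geometry $\Pi$ is irreducible, so it contains a projective frame. Since $n\geq2$, the classical construction of coordinates by joins and meets shows that $\Pi$ is the geometry of subspaces of a $K_1$-form $\bV_1$ of $\bV$, for some subfield $K_1\subset K$. The apartments of $\cB$ correspond to the decompositions of $\bV_1$ into a direct sum of lines.

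For $0\neq\xi\in\bV_1$ let $\ord_x(\xi)=\max\{j\mid\xi\in\pi^j\Lambda_x\}$. An edge of $\cB$ and the point $K\xi$ of $\Pi$ belong to a common apartment. By Proposition~\ref{latt}~$(iv)$, the class $\epsilon(\xi)$ of $\ord_x(\xi)$ modulo $d$ is therefore independent of $x$. Let $\xi,\xi'\in\bV_1$ be independent, and choose an apartment with $b_1\in K\xi$ and $b_2\in K\xi'$. For $x$ in this apartment one has
\[
\ord_x(\xi+\xi')=\min(\ord_x\xi,\ord_x\xi'),
\]
and each of the two terms realizes the minimum for a suitable $x$. Hence $\epsilon(\xi)=\epsilon(\xi+\xi')=\epsilon(\xi')$. So $\epsilon$ is constant, which implies $\val(K_1^\times)\subset d\Z$. After multiplying $\bV_1$ by a power of $\pi$ we have $\epsilon=0$. The $\Lambda_x$ are then exactly the lattices
\begin{equation}\label{all}
\bigoplus_i\varpi^{a_i}R\,\xi_i,\qquad a_i\in\Z,\quad(\xi_i)\text{ a basis of }\bV_1.
\end{equation}

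Next we show that $d\in\val(K_1^\times)$. Let $\Lambda_z$ be the lattice \eqref{all} with $a=(1,0,\ldots,0)$, and $v$ the vertex below $z$. Every edge at $v$ lies in an apartment, so every element of $M_v$ is the reduction of a multiple of a vector $\sum c_i\xi_i$ with $c_i\in K_1$. If $d\notin\val(K_1^\times)$, one never has $\val(c_1)-d=\val(c_j)$ with $c_1,c_j\neq0$. The reduction then lies either on the first axis or in the complementary coordinate hyperplane. This contradicts the connectedness of $M_v$.

Thus the lattices \eqref{all} are the $R$-spans of the lattices of $\bV_1$. By Proposition~\ref{latt}~$(i)$ only finitely many of them lie between $\varpi\Lambda_z$ and $\Lambda_z$, so the residue field of $K_1$ is finite. The closure $K_0$ of $K_1$ in $K$ is then a local field, and $\bV_0=\bV_1\otimes_{K_1}K_0$ has the same lattices as $\bV_1$.\endproof

\subsection{The uniformization theorem}

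We first recall Deligne's description of the formal model $\hat\Omega$ of the Drinfeld space of $\bV_0$ (\cf\cite{RZ}, Chapter~3). Let $R_0$ be the ring of integers of $K_0$. A simplex $\sigma$ of the building is a strictly increasing chain $(\eta_i)_{i\in\Z}$ of lattices of $\bV_0$, stable under homotheties. It defines an open subset $\hat\Omega_\sigma$. A morphism from a formal scheme to $\hat\Omega_\sigma$ is given by a chain of maps of line bundles $\cL_i\to\cL_{i+1}$, periodic like $(\eta_i)$, and by compatible $R_0$-linear maps $\eta_i\to H^0(\cL_i)$, such that
\begin{equation}\label{deligne}
\text{every $\xi\in\eta_i\setminus\eta_{i-1}$ gives a nowhere vanishing section of $\cL_i$.}
\end{equation}
One passes to a face of $\sigma$ by omitting terms of the chain. The component of the special fibre associated to a vertex $\eta$ is the wonderful model of the arrangement of all the lines in the reduction of $\eta$ (\cf\cite{Mus,Ito}).

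For a torsion free discrete cocompact subgroup $\Gamma\subset\PGL(\bV_0)$, the quotient $\Gamma\backslash\hat\Omega$ is the completion of a projective $R_0$-scheme $\cX_\Gamma$ with ample dualizing sheaf \cite{Mus,Kur}. It is strictly semistable when no element of $\Gamma$ moves a vertex to a neighbour, for instance when $\Gamma$ preserves the types.

\begin{thm}\label{main}
Let $\cX$ be a proper strictly semistable $R$-scheme of relative dimension $n\geq2$, with connected special fibre. The following conditions are equivalent.

$(i)$~The dualizing sheaf $\omega_{\cX/R}$ is ample, and each open component $U_v$ of the special fibre is isomorphic to the complement of finitely many $k$-rational hyperplanes in $\P^n_k$.

$(ii)$~There are a local field $K_0\subset K$ and a torsion free discrete cocompact subgroup $\Gamma$ of $\PGL_{n+1}(K_0)$ such that $\cX\simeq\cX_\Gamma\otimes_{R_0}R$.

\noindent In that case $\Gamma$ is the fundamental group of the dual complex of the special fibre.
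\end{thm}

\proof The implication $(ii)\Rightarrow(i)$ is the theorem of Mustafin and Kurihara. Assume $(i)$. The restriction of $\omega_{\cX/R}$ to $X_v$ is $K_{X_v}+\partial_v$, so the special fibre is a stable linear variety and Proposition~\ref{field} applies. We set $\eta_x=\Lambda_x\cap\bV_0$. For $z$ above $v$, Proposition~\ref{latt} identifies $M_v$ with the arrangement of all the lines of $\eta_z/\eta_{z-1}$, and the flat $x\in[z-1,z]$ with the set of lines of $\eta_x/\eta_{z-1}$.

Let $\sigma$ be a simplex of $\cB$ and $(x_i)$ the chain of $\cE$ above it. We check \eqref{deligne} on $\fY_\sigma$ for the maps $\eta_{x_i}\to H^0(\cL_{x_i})$. Let $\xi\in\eta_{x_i}\setminus\eta_{x_{i-1}}$, let $v$ be a vertex of $\sigma$, and let $z$ be the element above $v$ with $z-1<x_i\leq z$. Then $x_{i-1}$ and $x_i$ are flats $G^-\subset G$ of $M_v$, and $\xi$ restricts on $X_v$ to a non-zero multiple of the section of $\alpha_G$ given by some $e\in G\setminus G^-$. By Lemma~\ref{wond}~$(i)$ it vanishes only on the $D_F$ with $e\in F$ and $F\not\supset G$. The flats associated to the other vertices of $\sigma$ either contain $G$ or are contained in $G^-$. Hence these divisors $D_F$ do not meet $\fY_\sigma$, which proves \eqref{deligne}.

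The resulting morphisms are compatible with passing to faces. They define
\[
f:\fY\to\hat\Omega\,\hat\otimes_{R_0}R.
\]
The morphism $f$ sends $X_v$ to the component indexed by $v$, and on $U_v$ it commutes with the maps to $\P(V_v)$. Both components are the wonderful model of $M_v$, so $f$ restricts to an isomorphism between them which respects the boundary divisors. A scheme with simple normal crossings is obtained by gluing its components along their intersections. Thus $f$ is an isomorphism on special fibres, and by flatness it is an isomorphism.

An element $\gamma$ of the deck group $\Gamma$ preserves the labels $r(v,w)$. It therefore lifts to an automorphism $\tilde\gamma$ of the semimodule $\cE$, unique up to $x\mapsto x+m$. By Lemma~\ref{glue} and the uniqueness of lifts there is an isomorphism $\gamma_*\cL_o\simeq\cL_{\tilde\gamma o}$, unique up to $R^\times$. It gives an automorphism of $\bV$, well defined up to a scalar, which maps each $\Lambda_x$ to $\Lambda_{\tilde\gamma x}$. This automorphism preserves the geometry $\Pi$ and its frames, so its class lies in $\PGL(\bV_0)$. We obtain a homomorphism $\Gamma\to\PGL(\bV_0)$ for which $f$ is equivariant, and which induces the given action on $\cB$. That action is free and cocompact. Hence the homomorphism is injective, with discrete and cocompact image. The image is torsion free, since a finite group fixes a point of $\cB$. Finally $\hat\cX\simeq(\Gamma\backslash\hat\Omega)\hat\otimes_{R_0}R$, and an isomorphism between the completions of proper $R$-schemes is algebraic.\endproof

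The three descriptions of the geometry which were used in the proof correspond as follows.

\medskip
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}
\hline
Special fibre $Y$ & Semimodule $\cE$ over $\zmax$ & Local field $K_0$\\
\hline
Component & Point of $\P(\cE)$ & Homothety class of lattices\\
\hline
Intersection of $j$ components & Subsemimodule $\F^{(j)}$ & Chain of lattices of period $j$\\
\hline
Line bundle $L_x$ & Linear form $\langle x,\cdot\rangle$ on the dual & Lattice $\eta_x$\\
\hline
\end{tabular}
\end{center}
\medskip

\begin{cor}\label{cor}
Let $\cX$ be as in Theorem~\ref{main} and fulfill $(i)$.

$(i)$~The residue field $k$ has positive characteristic, and $\cX$ is defined over the ring of integers of a local subfield $K_0$ of $K$.

$(ii)$~The fundamental group of the dual complex is an arithmetic lattice of $\PGL_{n+1}(K_0)$.

$(iii)$~If $K$ has characteristic zero, the generic fibre of $\cX_\Gamma$ becomes a quotient of the complex unit ball under any embedding $K_0\subset\C$.
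\end{cor}

\proof $(i)$~is contained in Theorem~\ref{main}.

$(ii)$~The group $\PGL_{n+1}(K_0)$ has rank $n\geq2$, so its cocompact lattices are arithmetic \cite{Mar,Ven}.

$(iii)$~By \cite{Mus,Kur} the Chern numbers of the generic fibre are proportional to those of $\P^n$. Its canonical bundle is ample, and one applies the equality case of Yau's inequality \cite{Yau}.\endproof

\begin{rem}\label{sharp}{\rm
$a)$~For $n=1$ a totally degenerate curve is still uniformized \cite{Mum}, but no local field need exist, as one sees over $\C((t))$. The assumption $n\geq2$ enters in Lemma~\ref{radon} and in the construction of coordinates in Proposition~\ref{field}.

$b)$~Ampleness cannot be omitted. Totally degenerate abelian varieties over $\C((t))$ have, after a finite extension, strictly semistable models whose open components are tori. Semistability cannot be omitted either: the product of the stable models of two Mumford curves has an ample dualizing sheaf, and its open components are complements of lines in $\P^2$.

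$c)$~Theorem~\ref{rigid} and Proposition~\ref{build} use only the special fibre, whereas Proposition~\ref{field} needs the lift to $R$. Let a group act freely and cocompactly, preserving types, on a building of type $\tilde A_2$ and order two. One can glue copies of the plane over $\F_2$, blown up at its seven rational points, according to the quotient complex. Indeed each double curve carries three marked points, so the gluings exist and are unique. The two self-intersections of a double curve are $-1$ and $-2$, so \eqref{triple} holds and one obtains a stable linear surface. When the building is exotic, as in \cite{Barre}, Theorem~\ref{main} shows that this surface is not the special fibre of any proper strictly semistable scheme, in equal or in mixed characteristic.
}\end{rem}

\end{document}
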